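\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\arsinh}{arsinh}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{nb}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[One-point blow-up for mKdV]{Classification of one-point blow-up for the modified Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35B44, 35C06, 37K15}
\keywords{Isolated singularity, type II blow-up, self-similar solution, non-uniqueness, modified Korteweg-de Vries equation}

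\begin{document}
\setlength{\parindent}{0em}
\setlength{\parskip}{0.4em}

\begin{abstract}
We classify the smooth solutions of the defocusing modified KdV equation which vanish at $t=0$ away from the origin, with no assumption on their size, their blow-up rate or their behavior at spatial infinity. They are parametrized by entire functions of zero exponential type. Constants give the self-similar solutions. All the others blow up faster, and every rate $t^{-\gamma}$ with $1/3\le\gamma<1/2$ occurs. In particular, uniqueness fails in $C_tH^s$ for all $s<-1/2$, even for zero data and solutions which are smooth for $t>0$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of the problem and motivation}

This paper is about the singularities of the real modified Korteweg-de Vries equation
\begin{equation}\tag{mKdV}\label{mKdV}
\partial_tu+\partial_x^3u=2\partial_x(u^3),\qquad t>0,\quad x\in\R .
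\end{equation}
This sign is usually called defocusing. Up to a factor $\sqrt2$ in $u$, it is the sign $+$ of \cite{CC22}. The opposite sign leads to a different answer (Theorem \ref{thm:foc}).

\medskip

The scaling $u\mapsto\lambda u(\lambda^3t,\lambda x)$ preserves the equation. Its fixed points are the self-similar solutions $t^{-1/3}V(x/t^{1/3})$, where $V$ is a Painlevé II transcendent. They include solutions whose initial datum is a Dirac mass \cite{DK}, which lies just outside the well-posedness theory in $H^s$, $s>-1/2$ \cite{HKV}. Self-similar solutions govern the large time behavior \cite{DZ}. Their blow-up at $t=0$ describes the formation of corners in the curve flows attached to mKdV \cite{GP,PV}.

\medskip

Correia and Côte \cite{CC22} showed that a small self-similar blow-up survives the addition of a small regular profile at $t=0$. They later allowed subcritical profiles of any size \cite{CC24}; see also \cite{CCV}. These results take the self-similar singularity as given. They leave open the converse question: \emph{in which ways can a solution of \eqref{mKdV} concentrate at a point, and must it do so self-similarly?} For positive solutions of the heat equation with absorption, the corresponding problem has a classical answer \cite{BPT,Os}, which rests on the maximum principle.

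\medskip

We answer this question for solutions which vanish at $t=0$ away from one point. They form an explicit infinite-dimensional family, in which the self-similar solutions are a single curve. Every other member blows up faster than $t^{-1/3}$ (type II blow-up), and we determine the rate. To our knowledge, neither the classification nor type II blow-up was known for this equation.

\medskip

The closest earlier constructions concern KdV. Grudsky, Remling and Rybkin \cite{GRR} solved it for very rough data carried by a half-line. Cohen and Kappeler \cite{CK} found smooth solutions with zero data on a proper subdomain of $\{t>0\}$. On the circle, rough non-unique solutions of generalized KdV equations were recently built by convex integration \cite{GMPR}. The solutions found here are smooth on the whole half-plane $\{t>0\}$.

\subsection{Definitions and statement of the main results}

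The Airy kernel tends to zero smoothly on $x>0$, but only weakly on $x<0$, where it oscillates. Our definition reflects this asymmetry. For $T\in(0,+\infty]$, let $\q I(T)$ be the set of real solutions $u\in C^\infty((0,T)\times\R)$ of \eqref{mKdV} such that
\begin{itemize}
\item[(I1)] $u(t)\to0$ in $C^2_\loc((0,+\infty))$ as $t\to0^+$;
\item[(I2)] $\int_{-1}^xu(t,y)\,dy\to0$ as $t\to0^+$, locally uniformly in $x\in(-\infty,0)$;
\item[(I3)] $u\in L^2_\loc([0,T)\times(-\infty,0))$.
\end{itemize}
Nothing is required near the point $(0,0)$, or as $|x|\to\infty$.

Let us explain formally what to expect. The solutions of the Airy equation which start from a distribution supported at the origin are indexed by polynomials, the Fourier transforms of these distributions. The nonlinear substitute for the Fourier transform is the scattering coefficient $b$, recalled in Section \ref{sec:est}. Consider the data $h(\delta_0-\delta_\e)$ with $\e e^{2h}=2$. As $\e\to0$ they tend to zero as distributions, but their coefficient tends to $b(k)=ik$. Thus something remains at the origin which distributions do not detect. It is a point mass in the associated Krein string (see \cite{BD} for this correspondence). Stacking such defects produces polynomials and, in the limit, entire functions.

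For an entire function $b$, write $M_b(K)=2+\max_{|k|\le K}|b(k)|$. Let $\q B$ be the set of entire functions $b$ which are real on $i\R$ and satisfy
\begin{equation}\label{def:B}
\log M_b(K)=o(K)\ \text{ as }K\to\infty,\qquad \int_\R\frac{\log(1+|b(\xi)|^2)}{1+\xi^2}\,d\xi<\infty .
\end{equation}
Both conditions in \eqref{def:B} hold as soon as $b$ has order less than $1$.

\begin{thm}[Classification]\label{thm:class}
There is a family $(u_b)_{b\in\q B}$ in $\q I(+\infty)$ such that, for any $T$, every $u\in\q I(T)$ is the restriction of $u_b$ for exactly one $b\in\q B$. Moreover,
\[
u_b(t)\to\arsinh(b(0))\,\delta_0\quad\text{in }\q D'(\R)\text{ as }t\to0^+,
\]
and $u_b$ is self-similar if and only if $b$ is constant.
\end{thm}

The growth of $b$ can be read from the blow-up rate, and conversely. Call \emph{gauge} a nondecreasing function $\omega:[K_0,\infty)\to[1,\infty)$ such that $K^{-\rho}\omega(K)$ is nonincreasing for some $\rho<1$. For small $t$, let $\kappa_\omega(t)$ be the solution of $t\kappa^3=\omega(\kappa)$. We write $f\asymp g$ when $f=O(g)$ and $g=O(f)$.

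\begin{thm}[Blow-up rates]\label{thm:rate}
Let $b\in\q B$. Then $\|u_b(t)\|_{L^\infty}=o(t^{-1/2})$ as $t\to0^+$. For any gauge $\omega$,
\[
\|u_b(t)\|_{L^\infty}=O(\kappa_\omega(t))\ \text{ as }t\to0^+\quad\Longleftrightarrow\quad\log M_b(K)=O(\omega(K))\ \text{ as }K\to\infty .
\]
If $\omega$ is unbounded and $\log M_b\asymp\omega$, then $\|u_b(t)\|_{L^\infty}\asymp\kappa_\omega(t)$.
\end{thm}

\begin{cor}\label{cor}
\leavevmode
\begin{enumerate}
\item \emph{(Gap.)} If $u\in\q I(T)$ and $\|u(t)\|_{L^\infty}=o\big((|\log t|/t)^{1/3}\big)$, then $u$ is self-similar. The rate $\|u_b(t)\|_{L^\infty}\asymp(|\log t|/t)^{1/3}$ holds exactly when $b$ is a nonconstant polynomial.
\item \emph{(Continuum of rates.)} For each $\gamma\in(1/3,1/2)$ there is $b\in\q B$ with $\|u_b(t)\|_{L^\infty}\asymp t^{-\gamma}$.
\item \emph{(Non-uniqueness.)} If $b\in\q B$ has order zero, then
\[
u_b\in C([0,\infty),H^s(\R))\cap L^p_\loc([0,\infty)\times\R)\quad\text{for all }s<-1/2,\ p<4 .
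\]
Hence every datum $c\delta_0$, including $0$, has infinitely many distributional solutions in this class, all smooth for $t>0$.
\item \emph{(Instability.)} Let $b_0\in\R$, $b_\e(k)=b_0+i\e k$ and $s<-1/2$. Then $u_{b_\e}(1)\to u_{b_0}(1)$ in $H^s\cap L^\infty$ as $\e\to0$, although $u_{b_\e}$ has type II blow-up for every $\e\ne0$.
\end{enumerate}
\end{cor}

These phenomena are specific to the defocusing sign. For the other sign we prove rigidity, under some assumptions at infinity.

\begin{thm}[The focusing equation]\label{thm:foc}
Let $u$ be a smooth real solution of $\partial_tu+\partial_x^3u=-2\partial_x(u^3)$ on $(0,T)\times\R$, with $|u|^3+|u_x|+|u_{xx}|=O(1+|x|)$ locally uniformly in $t\in(0,T)$. Assume \emph{(I1)}. Assume also that, for each $\e>0$, $\int_x^yu(t)\to0$ as $t\to0^+$, uniformly for $x,y\ge\e$ and for $x,y\le-\e$. Then $u$ is self-similar on $(0,T_0)\times\R$ for some $T_0>0$.
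\end{thm}

\begin{nb}
Corollary \ref{cor} is consistent with \cite{CC22,CC24}, where uniqueness and stability are proved in spaces of critical or subcritical regularity. It shows that a logarithmic loss in the critical bound $\|u(t)\|_{L^\infty}\lesssim t^{-1/3}$ is enough to destroy uniqueness. On the other hand, we only treat a zero background. Solutions whose trace away from the origin is a nonzero function, such as $\alpha/x$, are not covered.
\end{nb}

Section \ref{sec:est} contains the main estimate. It bounds $u(t,x)$ by the size of the set where the two Weyl functions at $x$ fail to continue each other analytically. The contour is the one of Deift and Zhou \cite{DZ}. However, the reflection coefficient is now extremely close to the unit circle, as in the collisionless shock region of KdV \cite{DVZ}, and we replace local parametrices by a maximum principle. In Section \ref{sec:approx} we obtain $u_b$ as a limit of Schwartz solutions. In Section \ref{sec:proof} we show that the Weyl solutions of any smooth solution follow the Lax flow; compare \cite{Sa,LY}, where boundedness is assumed. This gives uniqueness. A local conservation law, of the kind used in \cite{HKV}, then identifies $b$.

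\section{Linear and pointwise estimates}\label{sec:est}

In this section and the next, implicit constants are absolute unless stated otherwise. We write $\C_+=\{\Im k>0\}$, $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.

Equation \eqref{mKdV} is the compatibility condition \cite{AKNS} of the system for $\Psi=(\psi_1,\psi_2)^\top$
\begin{equation}\label{lax}
\begin{aligned}
\Psi_x&=(-ik\sigma_3+u\sigma_1)\Psi,\\
\Psi_t&=\big(-(4ik^3+2iku^2)\sigma_3+(4k^2u+2u^3-u_{xx})\sigma_1+2iku_x\sigma_3\sigma_1\big)\Psi .
\end{aligned}
\end{equation}
Both equations are invariant under $\Psi(k)\mapsto\sigma_1\Psi(-k)$, and they are real for $k\in i\R$. The first one gives
\begin{equation}\label{expand}
\partial_x(|\psi_1|^2-|\psi_2|^2)=2\Im k\,|\Psi|^2 .
\end{equation}
Let $\q T(x,y)$ be its transfer matrix from $y$ to $x$. For any continuous real potential, this equation is in the limit point case at both ends \cite{CG}. That is, for $k\in\C_+$, the solutions which are square integrable near $\pm\infty$ form a line $\C\Psi^\pm$. The \emph{Weyl functions}
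\[
f_-(x,k)=\psi_2^-/\psi_1^-,\qquad f_+(x,k)=\psi_1^+/\psi_2^+
\]
map $\C_+$ holomorphically into the unit disc and are real on $i\R_+$. The image of the closed unit disc under the Möbius action of $\q T(x,y)$ on the corresponding ratio shrinks to $f_\pm(x,k)$ as $y\to\pm\infty$. We use two consequences.

(W1) The Weyl functions solve
\begin{equation}\label{ricc}
\partial_xf_\pm=\mp2ikf_\pm+u(1-f_\pm^2).
\end{equation}
Duhamel's formula gives $|f_\pm|\le\|u\|_{L^\infty}/\Im k$. Along any ray in $\C_+$ it also gives $f_\pm=\pm u/(2ik)+O(|k|^{-2})$, with a constant depending only on the ray and on the $C^1$ norm of $u$ near $x$. For smooth $u$, iteration yields an expansion $f_-\sim\sum_{j\ge0}\alpha_jk^{-j-1}$. Here $\alpha_j$ is a nonzero multiple of $\partial_x^ju$ plus a polynomial in lower derivatives, homogeneous of weight $j+1$ when $\partial_x^lu$ has weight $l+1$.

(W2) If $\theta_x=u$, then $\Theta=e^{-\theta\sigma_1}\Psi$ solves
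\begin{equation}\label{gauge}
\Theta_x=-ik\sigma_3e^{2\theta\sigma_1}\Theta .
\end{equation}
So $\q T$ depends continuously on $\theta$ for locally uniform convergence. By the shrinking of the discs, so does $f_\pm(x,k)$, and only the half-line between $x$ and $\pm\infty$ matters.

\begin{lem}[Identities on the imaginary axis]\label{lem:id}
Let $u$ be a smooth solution, $K>0$, and $\Psi\neq0$ a real solution of \eqref{lax} with $k=iK$. Then $g=\psi_1^2-\psi_2^2$ satisfies
\begin{equation}\label{g}
g_x=2K|\Psi|^2,\qquad |g_{xx}-4K^2g|\le2|u|g_x,\qquad g_t+g_{xxx}=6u^2g_x .
\end{equation}
If $g>0$, define $w$ by $\tanh w=\psi_2/\psi_1$ and let $D=\cosh2w-1$. Then
\begin{gather}
u=w_x+K\sinh2w,\qquad \partial_x\log g=2K(1+D),\label{w}\\
D_t+D_{xxx}=J_x,\qquad J:=6(1+D)w_x^2+2K^2D^2(D+3)\ge0 .\label{cons}
\end{gather}
\end{lem}

\begin{proof}
From \eqref{lax} we compute $g_x=2K|\Psi|^2$, $g_{xx}=4K^2g+8Ku\psi_1\psi_2$ and
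\begin{align*}
g_{xxx}&=(8K^3+8Ku^2)|\Psi|^2+8Ku_x\psi_1\psi_2,\\
g_t&=(-8K^3+4Ku^2)|\Psi|^2-8Ku_x\psi_1\psi_2 .
\end{align*}
This gives \eqref{g}. The identities \eqref{w} follow from \eqref{ricc} and $|\Psi|^2=g\cosh2w$. Finally, $h=\frac12\log g$ solves $h_t+h_{xxx}=6u^2h_x-6h_xh_{xx}-4h_x^3$. By \eqref{w} the right side equals $KJ-4K^3$, and differentiating in $x$ gives \eqref{cons}.
\end{proof}

The last equation in \eqref{g} is also satisfied by the diagonal Green's function \cite{HKV,FKV}.

\medskip

Let $b$ be entire and real on $i\R$, and suppose that the integral in \eqref{def:B} converges. Let $a$ be the outer function on $\C_+$ which is positive on $i\R_+$ and has $|a|^2=1+|b|^2$ on $\R$. Then $|a|\ge1$. Define
\begin{equation}\label{def:Lambda}
\Lambda(K):=1+\log a(iK)=1+\frac2\pi\int_0^\infty\frac{K\log|a(\xi)|}{\xi^2+K^2}\,d\xi .
\end{equation}
Observe that $\Lambda(K)/K$ decreases to $0$ as $K\to\infty$.

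\begin{lem}[Growth of $a$ and $b$]\label{lem:growth}
We have $b\in\q B$ if and only if $|b(\pm k)|\le|a(k)|$ on $\C_+$. In that case
\begin{equation}\label{growth}
\log M_b(K)+\sup\{\log|a(k)|:k\in\C_+,\ |k|\le K\}\lesssim\Lambda(K).
\end{equation}
In particular, $\Lambda(K')\lesssim\Lambda(K)$ for $K'\le K$.
\end{lem}

\begin{proof}
If $b$ has zero exponential type and a convergent logarithmic integral, then in each half-plane $\log|b|$ is bounded by the Poisson integral of $\log^+|b|$ \cite[III.E]{Ko}. Hence $|b(\pm k)|\le|a(k)|$.

Now assume this inequality. For $0<y\le4K$, the semigroup property of the Poisson kernel gives
\[
\int_{-4K}^{4K}\log|a(\xi+iy)|\,d\xi\lesssim K\log a(i(K+y))\lesssim K\Lambda(K).
\]
The sub-mean value inequality for $\log|b|$ on discs of radius $K$ then shows that $\log M_b(2K)\lesssim\Lambda(K)=o(K)$. Thus $b\in\q B$. To bound $\log|a(k)|$ for $|k|\le K$, split its Poisson integral at $|\xi|=2K$. Use the bound on $M_b$ for the inner part and \eqref{def:Lambda} for the outer part.
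\end{proof}

We now recall the scattering theory of Schwartz solutions \cite{AKNS,BC,DZ}. For $\Im k\ge0$, normalize
\[
\Psi^-=e^{-ikx}(a_-,b_-)^\top,\qquad\Psi^+=e^{ikx}(b_+,a_+)^\top,
\]
by requiring $(a_\pm,b_\pm)\to(1,0)$ as $x\to\pm\infty$. Thus $f_\pm=b_\pm/a_\pm$, and $e^{-4ik^3t}\Psi^-$ solves \eqref{lax}. For real $k$,
\begin{equation}\label{scat}
\Psi^-(k)=a(k)\,\sigma_1\Psi^+(-k)+b(k)e^{8ik^3t}\,\Psi^+(k),
\end{equation}
where $a,b$ do not depend on $t$, and $a$ is the outer function with $|a|^2=1+|b|^2$ on $\R$. Conversely, every Schwartz function $b$ with $b(-\xi)=\overline{b(\xi)}$ comes from a unique global real Schwartz solution.

At fixed $(t,x)$, the functions $a_\pm-1$ and $b_\pm$ are holomorphic in $\C_+$, continuous up to $\R$, and $O(1/|k|)$. They satisfy $|a_\pm|\ge1$ and $\overline{a_\pm(k)}=a_\pm(-\bar k)$. On $\R$ we have $|a_\pm|^2-|b_\pm|^2=1$. Finally,
\begin{equation}\label{trace}
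\int_\R\log|a_+(\xi)|\,d\xi=\frac\pi2\int_x^\infty u^2,\qquad b(0)=\sinh\int_\R u,\qquad f_-(x,0)=\tanh\int_{-\infty}^xu .
\end{equation}

Put
\[
\Phi=2kx+8k^3t,\qquad G=\frac1{1-f_+f_-},\qquad\eta_\pm=\pm\frac{b(\pm k)}{a(k)}e^{\pm i\Phi}.
\]
The Wronskian of $\Psi^\pm$ gives $a_+a_-=aG$. The components of \eqref{scat}, and of its inverse relation, read
\begin{equation}\label{refl}
a_\pm(-k)=\frac G{a_\pm}-\eta_\pm b_\pm,\qquad b_\pm(-k)=\frac{Gf_\mp}{a_\pm}-\eta_\pm a_\pm ,
\end{equation}
where the right sides are evaluated at $k$. If $b$ is entire, these formulas extend $a_\pm$ and $b_\pm$ to entire functions, and they hold in $\C_+$. Then $f_\pm$ is meromorphic in $\C$.

Clearly $\Re G\ge1/2$. Write $U=\|u(t)\|_{L^\infty}$. By (W1), $|f_-|\le1/2$ when $\Im k\ge2U$. Harnack's inequality on vertical lines, applied to $1-\Re(e^{i\phi}f_-)$, gives $1-|f_-|\ge\Im k/(4U)$ when $\Im k\le 2U$. Therefore
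\begin{equation}\label{G}
|G(k)|\le2+4U/\Im k,\qquad k\in\C_+ .
\end{equation}

Fix $t>0$ and $x\in\R$. For $\xi\in\R$ define
\[
k_0=\sqrt{\frac{\max(-x,0)}{12t}},\qquad d(\xi)=\big||\xi|-k_0\big|,\qquad\nu(\xi)=t\,d(\xi)^2(|\xi|+k_0).
\]
We say that $\xi$ is \emph{good} if there is $P\ge1$ such that
\begin{equation}\label{good}
\begin{gathered}
|a(k)|,\ |b(k)|,\ |b(-k)|\le e^P\quad\text{for }k\in\C_+,\ |k-\xi|\le d(\xi)/2,\\
P+\log^2(2+U/d(\xi))\le\e_0\,\nu(\xi).
\end{gathered}
\end{equation}
Here $\e_0$ is a small absolute constant, fixed by the next proof.

\begin{lem}[Continuation of the Weyl functions]\label{lem:cont}
Let $u$ be a Schwartz solution with $b$ entire. Let $\xi$ be good, and let $\pm$ be the sign of $|\xi|-k_0$. Then $f_\pm(-k)$ has no pole on the segment $[\xi,\xi+id(\xi)/80]$, and it is bounded by $3$ there. At the upper endpoint,
\[
|f_\pm(-k)-f_\mp(k)|\lesssim e^{-\nu(\xi)/32}.
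\]
\end{lem}

\begin{proof}
Write $d=d(\xi)$, $\nu=\nu(\xi)$, and use the variable $z=X+iY$ given by $k=\xi+dz/40$. Set $\Gamma=2+160U/d$ and $N=\Gamma\nu$. By \eqref{G}, $|G|\le\Gamma/Y$ for $0<Y\le1$. Adding $\log\Gamma$ and a constant to $P$, we may assume that $P$ is large and $\Gamma\le e^P$. If $\e_0$ is small, then $\nu$ is large, and $P/\nu$ and $\log^2N/\nu$ are as small as we wish.

We use the harmonic barrier $\beta(z)=X^2-Y^2+2Y$. It is nonnegative on $[-1,1]\times[0,1]$, and at least $1$ on the top and on the vertical sides.

\medskip
\emph{Step 1. Decay of $\eta_\pm$.} For $x\le0$ and $k=\xi'+iy$ we have $\Im\Phi=24ty(\xi'^2-k_0^2-y^2/3)$. For $x>0$ this expression is a lower bound, and only the sign $+$ occurs. If $|\xi'-\xi|\le d/4$, then $\pm(\xi'^2-k_0^2)\ge\frac9{16}d(|\xi|+k_0)$. Hence
\[
\pm\Im\Phi\ge\tfrac{13}{40}\nu Y\qquad\text{for }|X|\le10,\ 0\le Y\le1 .
\]
On this rectangle $|b(\pm k)/a(k)|\le e^P$, and this quotient has modulus at most $1$ when $Y=0$. Comparing its logarithm with translates of $P\beta$, we bound it by $e^{2PY}$ for $|X|\le9$. Therefore $|\eta_\pm|\le e^{-\nu Y/4}$, and \eqref{refl} gives
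\begin{equation}\label{key}
|a_\pm(\bar z)|\le\Gamma/Y+e^{-\nu Y/4}|a_\pm(z)|,\qquad|X|\le9,\ 0<Y\le1 .
\end{equation}

\medskip
\emph{Step 2. A rough bound on $a_\pm$.} For $0<Y\le1$ we have $|a_\pm|\le|aG|\le e^{2P}/Y$. With \eqref{key}, this gives $|a_\pm|\le2e^{2P}/|Y|$ for $|X|\le9$, $|Y|\le1$. Since $\log|Y|$ is locally integrable, the sub-mean value inequality for $\log|a_\pm|$ yields
\[
|a_\pm|\le e^{3P},\qquad|X|\le8,\ |Y|\le1 .
\]

\medskip
\emph{Step 3. Removing the factor $e^{3P}$.} Let $\delta=8/\nu$ and $|X_0|\le7$. On the rectangle $|X-X_0|\le1$, $-\delta\le Y\le1-\delta$, consider
\[
W(z)=|a_\pm(z)|\exp\big(-3P\beta(z-X_0+i\delta)\big).
\]
This is the modulus of a holomorphic function, and $W\le1$ on the top and on the vertical sides. On the bottom side, \eqref{key} gives
\[
W(X-i\delta)\le\Gamma/\delta+e^{-2+12P\delta}\,W(X+i\delta)\le\Gamma/\delta+\tfrac12\max W .
\]
By the maximum principle, $\max W\le2\Gamma/\delta=N/4$. Evaluating at $X=X_0$, we find $|a_\pm|\le Ne^{6PY}$ for $|X|\le7$, $-\delta\le Y\le1/2$. Consequently
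\begin{equation}\label{small}
|\eta_\pm||a_\pm|^2\le N^2e^{-\nu Y/8},\qquad|X|\le7,\ 0\le Y\le1/2 .
\end{equation}

\medskip
\emph{Step 4. Absence of poles.} The functions $H=a_\pm(k)a_\pm(-k)$ and $H_1=a_\pm(k)b_\pm(-k)$ are entire. Moreover $H$ is real on $\R$, and $f_\pm(-k)=H_1/H$. By \eqref{refl}, for $Y>0$,
\begin{equation}\label{H}
H=G-\eta_\pm a_\pm b_\pm,\qquad H_1-f_\mp H=-\eta_\pm a_\pm^2(1-f_+f_-).
\end{equation}
We have $|H|\lesssim N^2$ for $|X|\le7$, $|Y|\le1/2$: use Step 3 if $|Y|\le\delta$, and \eqref{small}--\eqref{H} otherwise. The second identity then gives $|H_1|\lesssim N^2$ on the upper half of this rectangle.

Let $Y_0=40\log N/\nu$, which is less than $1/2$. For $Y_0\le Y\le1/2$, the bound \eqref{small} is at most $N^{-3}$. Hence $\Re H\ge3/8$ and $|H_1/H|\le2$ there.

It remains to cross the strip $|Y|\le Y_0$. Suppose $v$ is subharmonic and $v\le CN^2$ on $\{|X-X_0|\le1,\ |Y|\le Y_0\}$, or on its upper half, and $v\le0$ on the horizontal sides. Comparison with a multiple of $\cosh((X-X_0)/Y_0)\cos(Y/Y_0)$ gives
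\[
v(X_0+iY)\le4CN^2e^{-1/Y_0}\le4C/N,
\]
because $\nu\ge120\log^2N$. Taking $v=3/8-\Re H$, we obtain $\Re H\ge1/4$ for $|X|\le6$, $|Y|\le1/2$. So $H_1/H$ is holomorphic there, and it is $O(N^2)$ for $Y\ge0$. It is bounded by $1$ on $Y=0$. Taking $v=|H_1/H|-2$ on the upper half, we obtain the bound $3$.

Finally, at $z=i/2$, \eqref{small} and \eqref{H} give $|H_1/H-f_\mp|\lesssim N^2e^{-\nu/16}\le e^{-\nu/32}$.
\end{proof}

\begin{lem}[Pointwise bounds]\label{lem:point}
Let $u$ be a Schwartz solution with $b$ entire. Let $A>0$, and suppose that every $\xi$ with $d(\xi)\ge A$ is good. Then
\[
|\partial_x^ju(t,x)|\lesssim_jA(k_0+A)^j,\qquad j\ge0 .
\]
If moreover $A\le k_0/4$, then $|f_-(\xi)|\lesssim A/k_0$ for real $\xi$ with $|\xi|\le k_0/2$.
\end{lem}

\begin{proof}
Let $Q=\{\xi+iy:d(\xi)\le A,\ |y|\le A/80\}$. This set consists of one or two rectangles, of total perimeter $O(A)$. Let $\Sigma$ be the part outside $Q$ of the graph $y=(|\xi|-k_0)/80$. On $\C\setminus Q$, define $F(k)=f_-(k)$ above the graph and $F(k)=f_+(-k)$ below it.

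By Lemma \ref{lem:cont}, $F$ is holomorphic off $Q\cup\Sigma$ and bounded by $3$, and its jump across $\Sigma$ is $O(e^{-\nu(\xi)/32})$. (For $|\xi|<k_0$, apply the lemma at $-\xi$ and replace $k$ by $-k$.) Moreover $F\to0$ at infinity. In the two sectors between $\R$ and $\Sigma$ this follows from Lindelöf's theorem, as $F$ is bounded and tends to $0$ along their sides. Cauchy's formula gives
\[
F(k)=\frac1{2\pi i}\int_{\partial Q\cup\Sigma}\frac{\varphi(s)}{s-k}\,ds,
\]
where $|\varphi|\lesssim1$ on $\partial Q$ and $|\varphi|\lesssim e^{-\nu/32}$ on $\Sigma$.

The point $k_0+A$ is good, so $tA^2(2k_0+A)\ge1$. Hence $\nu(\xi)\ge(d(\xi)/A)^2/3$ whenever $d(\xi)\ge A$, and
\[
\int_{\partial Q\cup\Sigma}|s|^j|\varphi(s)|\,|ds|\lesssim_jA(k_0+A)^j .
\]
Expanding $F=f_-$ along $i\R_+$, we obtain the same bound for the coefficient $\alpha_j$ of (W1). The bound on $\partial_x^ju$ follows by induction on $j$. If $A\le k_0/4$, then $[-k_0/2,k_0/2]$ lies above the graph, at distance $\gtrsim k_0$ from $Q\cup\Sigma$. This gives the last claim.
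\end{proof}

\section{Construction of an approximation sequence}\label{sec:approx}

Fix $b\in\q B$, with $a$ and $\Lambda$ as in \eqref{def:Lambda}. Define the frequency $\kappa=\kappa(t)$ and the length $\ell=\ell(t)$ of the singular core by
\[
t\kappa^3=\Lambda(\kappa),\qquad\ell=t\kappa^2=\Lambda(\kappa)/\kappa .
\]
Then $t\kappa^3=\kappa\ell\ge1$. As $t\to0^+$, we have $\kappa\to\infty$ and $\ell\to0$. Also,
\begin{equation}\label{LK}
\Lambda(K)\le t\kappa^2K\qquad\text{for }K\ge\kappa .
\end{equation}

Let $b_n(k)=b(k)e^{-k^2/n}$, which is a Schwartz function on $\R$. Let $a_n$ be the associated outer function and $u_n$ the associated Schwartz solution. Then $1\le|a_n|\le|a|$, and $a_n\to a$ pointwise in $\C_+$.

\begin{prop}[A priori bounds]\label{prop:apriori}
There is an absolute constant $C_0$ such that, for $t>0$ and $n\ge C_0\kappa^2$,
\begin{align}
|\partial_x^ju_n|&\lesssim_j\kappa(\kappa+k_0)^j&&\text{for all }x,\label{b1}\\
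|u_n|+k_0\sup_{|\xi|\le k_0/2}|f_-(\xi)|&\lesssim A_*:=\Big(\frac{\Lambda(k_0)+\log^2(k_0/\kappa)}{tk_0}\Big)^{1/2}\lesssim\kappa&&\text{if }k_0\ge C_0\kappa,\label{b2}\\
|u_n|&\lesssim\kappa e^{-\kappa x}&&\text{if }x\ge C_0\ell .\label{b3}
\end{align}
Moreover, for all $n$, all $t,K,T>0$ and all $y\in\R$,
\begin{equation}\label{b4}
\|(K^2-\partial_x^2)^{-1/2}u_n(t)\|_{L^2}\lesssim\frac{\Lambda(K)}{K^{1/2}},\qquad\int_0^T\!\!\int_y^{y+1}u_n^2\lesssim(1+T)\Lambda(1).
\end{equation}
\end{prop}

\begin{proof}
Given $\xi$, write $K=|\xi|+k_0$, so that $K\ge d$ and $\nu=td^2K$. By \eqref{growth}, the first line of \eqref{good} holds for $u_n$ with $P=C(\Lambda(K)+d^2/n)$. We only consider points with $K\ge\kappa$. For these, $d^2/n\le\nu/(nt\kappa)\le\nu/C_0$, so this term is harmless when $C_0$ is large.

\medskip
\emph{Step 1. The uniform bound.} If $d\ge M\kappa$ with $M\ge1$, then $\Lambda(K)\le\nu/M^2$ by \eqref{LK}, and $\nu\ge M^3$. Let $U=\|u_n(t)\|_{L^\infty}$, and fix $\e$ small. If $\e U\ge M\kappa$, with $M$ large depending on $\e$, then every $\xi$ with $d\ge\e U$ is good, whatever the value of $x$. Lemma \ref{lem:point} gives $U\le C\e U$, which is absurd. Hence $U\lesssim\kappa$. We may now apply Lemma \ref{lem:point} with $A$ a large multiple of $\kappa$, and this proves \eqref{b1}.

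\medskip
\emph{Step 2. The oscillatory region.} Let $k_0\ge C_0\kappa$. From \eqref{LK} and $t\kappa^3\ge1$ we get $A_*\lesssim\kappa$. By Lemma \ref{lem:growth}, $A_*^2\gtrsim\Lambda(\kappa)/(tk_0)=\kappa^3/k_0$. So if $d\ge MA_*$, then
\[
\nu\ge M^2\big(\Lambda(K)+\log^2(k_0/\kappa)\big),\qquad U/d\lesssim(k_0/\kappa)^{1/2}.
\]
These points are good when $M$ is a large absolute constant. For $C_0$ large we have $MA_*\le k_0/4$, and Lemma \ref{lem:point} gives \eqref{b2}.

\medskip
\emph{Step 3. Decay on the right.} Project \eqref{refl}, with the sign $+$, onto the Hardy space of the lower half-plane. For $k\in\C_+$ we obtain the Marchenko equations
\[
a_+(k)=1+\frac1{2\pi i}\int\frac{(\eta_+b_+)(s)}{s+k}\,ds,\qquad b_+(k)=\frac1{2\pi i}\int\frac{(\eta_+a_+)(s)}{s+k}\,ds .
\]
For $x>0$, the Gaussian factor allows us to move the contour from $\R$ to the curve $s=\xi+iy$, $y=\kappa+|\xi|/2$. On this curve $\Im\Phi\ge(2x-16\ell)y$. By \eqref{growth} and \eqref{LK}, we also have $|b_n/a_n|\lesssim e^{C\ell y}$ there. Hence, for $x\ge C_0\ell$,
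\[
\int|\eta_+|\,|ds|\lesssim e^{-\kappa x}/x\le\kappa e^{-\kappa x}/C_0 .
\]
As $|s+k|\ge\kappa$ and $|b_+|\le|a_+|$, the first equation gives $\sup_{\C_+}|a_+|\le2$. The second one, together with $u_n=\lim2ik\,b_+$, gives \eqref{b3}.

\medskip
\emph{Step 4. Conserved quantities.} Apply Lemma \ref{lem:id} to $e^{-4ik^3t}\Psi^-$ with $k=iK$. Integrating the second identity of \eqref{w} over $\R$, we find
\[
\int_\R D\,dx=\frac{\log a_n(iK)}K\le\frac{\Lambda(K)}K .
\]
We have $u_n=w_x+K\sinh2w$, with $2w^2\le D$ and $|\sinh2w|\le D+\sqrt{2D}$. The operator $K(K^2-\partial_x^2)^{-1/2}$ has norm $1$ on $L^2$, and norm $O(K^{1/2})$ from $L^1$ to $L^2$. The first bound in \eqref{b4} follows.

For the second, take $K=1$. Test \eqref{cons} against a bounded nondecreasing function $\phi$ with $\phi'\in C_c^\infty$ and $\phi'\ge1$ on $[y,y+1]$. This gives $\int_0^T\!\int J\phi'\lesssim(1+T)\Lambda(1)$, and $u_n^2\lesssim1+J$.
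\end{proof}

By \eqref{b1} and the equation, a subsequence of $u_n$ converges in $C^\infty_\loc((0,\infty)\times\R)$ to a solution, which we call $u_b$. Set
\[
c=\arsinh b(0),\qquad\theta(t,x)=c-\int_x^\infty u_b(t,y)\,dy .
\]
The bounds of Proposition \ref{prop:apriori} on $u_n$ and its derivatives pass to $u_b$. By \eqref{trace} and \eqref{b2}, after enlarging $C_0$,
\begin{equation}\label{b5}
|\theta(t,x)|\lesssim A_*/k_0\lesssim(\ell/|x|)^{1/2}\qquad\text{if }k_0\ge C_0\kappa .
\end{equation}

\begin{prop}[Properties of the limit]\label{prop:limit}
The solution $u_b$ belongs to $\q I(+\infty)$, and $u_b(t)\to c\delta_0$ in $\q D'(\R)$ as $t\to0^+$. Its left Weyl function satisfies
\begin{equation}\label{ident}
\lim_{t\to0^+}f_-(t,x,k)=e^{2ikx}\,b(k)/a(k),\qquad x>0,\ k\in\C_+ .
\end{equation}
Moreover,
\begin{equation}\label{lower}
m(K):=\frac1K\int_0^K\log|a(\xi)|\,d\xi\lesssim1+tK\|u_b(t)\|_{L^\infty}^2\qquad\text{for }K\ge\kappa(t).
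\end{equation}
\end{prop}

\begin{proof}
Interpolation between \eqref{b1} and \eqref{b3} gives $|\partial_x^ju_b|\lesssim_j\kappa^{j+1}e^{-\kappa x/2}$ for $x\ge C_0\ell$, and (I1) follows. Conditions (I2) and (I3) follow from \eqref{b5} and \eqref{b4}.

We see also that $\theta(t)\to c\mathbf 1_{x>0}$ locally uniformly on $\R\setminus\{0\}$. Since $u_b(t)$ is bounded in $H^{-1}$ by \eqref{b4}, $\theta(t)$ is bounded in $L^2_\loc$ for small $t$. So the convergence holds in $L^1_\loc$, and $u_b(t)\to c\delta_0$.

For the solution $u_n$ and real $k$, \eqref{ricc} and \eqref{scat} give
\[
e^{-2ikx}f_-(t,x,k)=\frac{b_n(k)}{a_n(k)}e^{8ik^3t}-\int_x^\infty e^{-2iky}u_n(1-f_-^2)\,dy .
\]
By \eqref{b3} and analytic continuation, this holds for $0\le\Im k<\kappa/4$. Letting $n\to\infty$ and using (W2), we obtain for $u_b$
\begin{equation}\label{b6}
\Big|e^{-2ikx}f_-(t,x,k)-\frac{b(k)}{a(k)}e^{8ik^3t}\Big|\lesssim e^{-\kappa x/2},\qquad x\ge C_0\ell,\quad0<\Im k<\kappa/4 .
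\end{equation}
This implies \eqref{ident}.

Finally, let $K\ge\kappa$. Choose $x<0$ so that $k_0$ is a large absolute multiple of $K$; then $|x|\lesssim tK^2$. By \eqref{b2}, the Weyl function of $u_n$ satisfies $|f_-|\le1/2$ on $[-K,K]$. On this interval $|a_-|^2\le4/3$, so that $|a_n|=|a_+a_-(1-f_+f_-)|\le2|a_+|$. By \eqref{trace},
\[
\int_0^K\log|a_n|\lesssim K+\int_x^\infty u_n^2 .
\]
Let $n\to\infty$. By \eqref{b3}, $\int_x^\infty u_b^2\lesssim tK^2\|u_b(t)\|_{L^\infty}^2+\kappa$, and \eqref{lower} follows.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Implicit constants may now depend on the solution under consideration.

\begin{lem}[Transport of Weyl solutions]\label{lem:transport}
Let $u$ be any smooth real solution of \eqref{mKdV} on $(0,T)\times\R$, let $k\in\C_+$, and let $\Psi$ solve \eqref{lax}. If $\Psi(t)$ is square integrable near $-\infty$ for one value of $t$, then it is so for all $t$. The same holds near $+\infty$.
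\end{lem}

\begin{proof}
The symmetry $(u,\Psi)(t,x)\mapsto(-u,\sigma_1\Psi)(-t,-x)$ exchanges the two ends, so we consider $-\infty$. It suffices to show that, for $t_0<t_1$, the flow of \eqref{lax} maps the line $\C\Psi^-(t_0)$ to $\C\Psi^-(t_1)$. By analyticity in $k$, we may take $k=iK$ and $\Psi$ real.

With the notation of Lemma \ref{lem:id}, $g(t_0,\cdot)>0$. If $g(t_1,\cdot)\ge0$, then $g_x=2K|\Psi|^2$ is integrable near $-\infty$ at time $t_1$, and we are done. Suppose instead that $g(t_1,\cdot)$ takes a negative value. Since $g_x\ge2K|g|$, it follows that $g(t_1,x)\to-\infty$ as $x\to-\infty$.

Let $L=1+2\max_{[t_0,t_1]}|g(t,0)|$. As $g$ increases in $x$, the function $q=L-g$ is positive on $[t_0,t_1]\times(-\infty,0]$, and $|g|\le q$ there. Put $h=\log q$ and $p=-h_x=g_x/q>0$. By \eqref{g},
\begin{align*}
h_t+h_{xxx}&=-6u^2p-3p\,g_{xx}/q-2p^3\\
&\le-6u^2p+6|u|p^2-2p^3+12K^2p\le-\tfrac12p^3+12K^2p .
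\end{align*}
Take $0\le\chi\in C_c^\infty(-1,0)$, not identically zero, and $\phi(x)=\chi(x+R)^3$ with $R>0$. Then $|\phi''|\lesssim\phi^{1/3}$, and Young's inequality gives
\[
\frac d{dt}\int h\phi\le\int\big(p\phi''-\tfrac12p^3\phi+12K^2p\phi\big)\le C(K,\chi),
\]
uniformly in $R$. But $h(t_0,\cdot)\le\log L$, whereas $h(t_1,x)\to+\infty$ as $x\to-\infty$. This is a contradiction for large $R$.
\end{proof}

The next proof adapts the Phragmén--Lindelöf argument used for the Borg--Marchenko theorem \cite{Be}.

\begin{prop}[Uniqueness]\label{prop:uniq}
If $u\in\q I(T)$, then $\lim_{t\to0^+}f_-(t,1,k)$ exists for every $k\in\C_+$. Two elements of $\q I(T)$ for which these limits agree are equal.
\end{prop}

\begin{proof}
By (I1), the time equation in \eqref{lax} at $x=1$ has continuous coefficients up to $t=0$. So there is a matrix solution $\mathbf Y(t,x,k)$ of \eqref{lax} with $\mathbf Y(0^+,1,k)=I$. It has determinant $1$, and it is entire in $k$ of order at most $3$.

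By Lemma \ref{lem:transport}, the Weyl solutions at all times are $\mathbf Yv_\pm$, for some vectors $v_\pm(k)$. Let $t\to0^+$ at $x=1$. By (I1) and (W2), $f_+(t,1,k)\to0$, so we may take $v_+=(0,1)^\top$. Similarly, $f_-(t,1,k)$ converges to the ratio of the components of $v_-$. Thus
\[
\mathbf Y\cdot(v_-,v_+)=\begin{pmatrix}1&f_+\\f_-&1\end{pmatrix}\begin{pmatrix}\mu_-&0\\0&\mu_+\end{pmatrix},\qquad\mu_+\mu_-(1-f_+f_-)=\det(v_-,v_+),
\]
for some nonzero scalars $\mu_\pm(t,x,k)$, with $\mu_+(0^+,1,k)=1$.

Let $k\to\infty$ along a ray in $\C_+$. By \eqref{lax} and (W1), at $x=1$ and uniformly down to $t=0$,
\[
\partial_t\log\mu_+=4ik^3+2iku^2+\big(4k^2u+O(|k|)\big)f_+=4ik^3+O(1).
\]
Also $\partial_x\log\mu_+=ik+uf_+$. Hence, for fixed $(t,x)$,
\[
\mu_+=\exp\big(4ik^3t+ik(x-1)+O(1)\big),\qquad f_\pm\to0 .
\]

Now let $u^1,u^2$ have the same vectors $v_\pm$, and set $E=\mathbf Y^1(\mathbf Y^2)^{-1}$. The formulas above show that $E(t,x,\cdot)$ is bounded on every ray in $\C_+$. Since $E(-k)=\sigma_1E(k)\sigma_1$, it is bounded on the opposite rays too. Choose finitely many such rays with angular gaps less than $\pi/3$. By the Phragmén--Lindelöf theorem, $E$ does not depend on $k$. On the other hand,
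\[
E_x=-ik[\sigma_3,E]+u^1\sigma_1E-u^2E\sigma_1 .
\]
So $E$ commutes with $\sigma_3$. It also commutes with $\sigma_1$, by the symmetry, and it has determinant $1$. Hence $E=\pm I$, and the last equation gives $u^1=u^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $u\in\q I(T)$. For $K\ge1$, Lemma \ref{lem:transport} allows us to apply Lemma \ref{lem:id} to the left Weyl solution. Thus $\tanh w=f_-(t,x,iK)$. We write $D_K$ for the corresponding density.

\medskip
\emph{Step 1. Control of $D_K$ across the origin.} We claim that
\begin{equation}\label{claim}
\Delta(K):=\limsup_{t\to0^+}\int_{-1}^1D_K(t,x)\,dx<\infty,\qquad\lim_{K\to\infty}\Delta(K)=0 .
\end{equation}

First, $|w|\lesssim1$ on $\{1\le|x|\le2\}$, uniformly for $K\ge1$ and small $t$. Indeed, by (I2), $u$ has a primitive with $|\theta|\le1$ on $[-3,-1]$. By \eqref{w}, $v=\theta-w$ solves $v_x=K\sinh2(\theta-v)$. So $\partial_x|v|\le-\sinh2(|v|-1)$ wherever $|v|>1$. Since $1/\sinh$ is integrable at infinity, $|v|\lesssim1$ on $[-2,-1]$, whatever the value of $v(-3)$. The same argument applies on $[1,2]$, starting from $x=1/2$.

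Choose $\phi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, with $\phi'\le0$ on $[1,2]$ and $\phi'=\zeta^2$ on $[-2,-1]$, where $\zeta\in C_c^\infty(-2,-1)$. On the latter interval $J\lesssim w_x^2+K^2\sinh^22w$. By \eqref{w},
\[
\int\zeta^2(w_x^2+K^2\sinh^22w)=\int\zeta^2u^2+2K\int\zeta\zeta'D_K .
\]
As $D_K\le|\sinh2w|$, the last term is at most $\frac12\int\zeta^2K^2\sinh^22w+C$. Since $J\ge0$, we get $\int J\phi'\le C(1+\int_{-2}^{-1}u^2)$. Testing \eqref{cons} against $\phi$, we obtain for small $0<s<t$
\[
\int D_K(s)\phi\le\int D_K(t)\phi+C\Big(t+\int_0^t\!\!\int_{-2}^{-1}u^2\Big),
\]
with $C$ independent of $K$. By (I3), $\Delta(K)$ is finite. For fixed $t$, (W1) shows that the first term on the right tends to $0$ as $K\to\infty$. Letting then $t\to0$, we obtain \eqref{claim}.

\medskip
\emph{Step 2. The transfer matrix of the singularity.} Take $K=1$, and let $\theta$ be the primitive of $u$ vanishing at $x=1$. Since $|v_x|\le1+D_1$, Step 1 shows that $v=\theta-w$ is bounded on $[-1,1]$ for small $t$. Hence $\theta(t,-1)$ and $\int_{-1}^1e^{2|\theta|}$ are bounded. By \eqref{gauge} and Gronwall's lemma, $\q T(1,-1)$ is locally bounded in $k\in\C$, uniformly for small $t$.

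Along some sequence $t_n\to0$, it therefore converges to an entire matrix, which we write as $e^{-ik\sigma_3}\q Me^{-ik\sigma_3}$. By (I1), (I2) and (W2),
\[
\q T(\e,-\e)\to e^{-ik\e\sigma_3}\q Me^{-ik\e\sigma_3}\qquad\text{for every }\e\in(0,1].
\]
The symmetries of \eqref{lax} give
\[
\q M=\begin{pmatrix}a(k)&b(-k)\\b(k)&a(-k)\end{pmatrix},
\]
where $a,b$ are entire and real on $i\R$. As $\det\q M=1$, we have $|a|^2=1+|b|^2$ on $\R$.

Let $k\in\C_+$. By \eqref{expand}, letting $n\to\infty$ and then $\e\to0$, the matrix $\q M$ does not decrease the form $|\psi_1|^2-|\psi_2|^2$. Apply this to the vectors $(1,0)^\top$ and $\q M^{-1}(0,1)^\top$. We get
\begin{equation}\label{ab}
|a(k)|^2\ge1+|b(\pm k)|^2,\qquad k\in\C_+ .
\end{equation}
Moreover $a>0$ on $i\R_+$. Indeed, there the first entry of $\q T(x,-\e)$ is real, equals $1$ at $x=-\e$, and has modulus at least $1$ for $x\geq-\e$.

\medskip
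\emph{Step 3. Identification.} By (I2) and (W2), $f_-(t,-1,k)\to0$ as $t\to 0^+$. So the left Weyl solution, normalized by $\psi_1^-(-1)=1$, converges at $x=1$ to $(e^{-2ik}a,b)^\top$ along $t_n$. In particular,
\begin{equation}\label{lim}
f_-(t_n,1,k)\to e^{2ik}b(k)/a(k).
\end{equation}
Integrating the second identity of \eqref{w} over $[-1,1]$, we also find
\[
\tfrac12\log\big(e^{4K}a(iK)^2-b(iK)^2\big)\le2K+K\Delta(K).
\]
With \eqref{ab} and \eqref{claim}, this gives $\log a(iK)=o(K)$.

The function $\log|a|$ is nonnegative and harmonic in $\C_+$, and continuous up to $\R$. So it is the Poisson integral of its boundary values plus $\tau\Im k$, and we have just shown that $\tau=0$. Hence the integral in \eqref{def:B} converges, and $a$ is the outer function associated with $b$. By \eqref{ab} and Lemma \ref{lem:growth}, $b\in\q B$. Comparing \eqref{lim} with \eqref{ident}, we conclude from Proposition \ref{prop:uniq} that $u=u_b$ on $(0,T)$.

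\medskip
\emph{Step 4. Conclusion.} By \eqref{ident}, $u$ determines $b/a$. Since $|b/a|^2=1-|a|^{-2}$ on $\R$, it determines $a$, and hence $b$. The initial datum was computed in Proposition \ref{prop:limit}.

Finally, $\lambda u_b(\lambda^3t,\lambda x)$ belongs to $\q I(+\infty)$ and has left Weyl function $f_-(\lambda^3t,\lambda x,k/\lambda)$. By \eqref{ident} and Proposition \ref{prop:uniq}, it equals $u_{b(\cdot/\lambda)}$. So $u_b$ is self-similar exactly when $b$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
By \eqref{b1}, $\|u_b(t)\|_{L^\infty}\lesssim\kappa=(\ell/t)^{1/2}=o(t^{-1/2})$.

Let $\omega$ be a gauge with exponent $\rho$. From \eqref{def:Lambda} and Lemma \ref{lem:growth},
\begin{equation}\label{dyadic}
m(K)\lesssim\log M_b(K)\lesssim\Lambda(K)\lesssim1+\sum_{j\ge0}2^{-j}m(2^jK).
\end{equation}
Since $\omega(2^jK)\le2^{\rho j}\omega(K)$, the conditions $\log M_b=O(\omega)$ and $\Lambda=O(\omega)$ are equivalent.

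Suppose $\Lambda\lesssim\omega$. If $\kappa\ge\kappa_\omega$, then $t\kappa^3\lesssim\omega(\kappa)\le t\kappa_\omega^2\kappa$. So in all cases $\kappa\lesssim\kappa_\omega$, and $\|u_b(t)\|_{L^\infty}\lesssim\kappa_\omega(t)$.

Conversely, suppose $\|u_b(t)\|_{L^\infty}\lesssim\kappa_\omega(t)$ for small $t$. For large $K$, take $t=(\Lambda+\omega)(K)/K^3$. Then $\kappa(t)\le K$ and $\kappa_\omega(t)\le K$, so that $t\kappa_\omega^3\le\omega(K)$. By \eqref{lower},
\[
m(K)\lesssim1+tK\kappa_\omega^2\lesssim(\Lambda+\omega)(K)^{1/3}\,\omega(K)^{2/3}.
\]
Insert this in \eqref{dyadic} and use $\Lambda(2^jK)\le2^j\Lambda(K)$. The series $\sum2^{-2(1-\rho)j/3}$ converges, so $\Lambda\lesssim(\Lambda+\omega)^{1/3}\omega^{2/3}$. Hence $\Lambda\lesssim\omega$.

Finally, suppose that $\log M_b\asymp\omega$ and $\omega$ is unbounded. Then $\Lambda\asymp\omega$ and $\kappa\asymp\kappa_\omega$. The terms with $j>j_0$ in \eqref{dyadic} contribute $O(2^{-(1-\rho)j_0}\Lambda(K))$, and they can be absorbed for a large fixed $j_0$. Take $K=\kappa(t)$ and apply \eqref{lower} to the remaining terms. We get
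\[
t\kappa^3=\Lambda(\kappa)\lesssim1+t\kappa\|u_b(t)\|_{L^\infty}^2 .
\]
As $\Lambda(\kappa)\to\infty$, it follows that $\|u_b(t)\|_{L^\infty}\gtrsim\kappa$ for small $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) For $\omega=\log K$ we have $\kappa_\omega\asymp(|\log t|/t)^{1/3}$. By Theorem \ref{thm:rate} and Liouville's theorem, the upper bound by this rate holds exactly when $b$ is a polynomial. If $b$ is a nonconstant polynomial, the lower bound holds too. If $b$ is constant, the rate is $O(t^{-1/3})$.

(2) Let $\rho=3-1/\gamma\in(0,1)$ and $b(k)=\prod_{j\ge1}(1+k^2j^{-2/\rho})$. Then $\log M_b\asymp K^\rho$, and the gauge $K^\rho$ gives $\kappa_\omega=t^{-\gamma}$.

(3) By \eqref{dyadic}, $\Lambda(K)\lesssim_\e K^\e$ for $K\ge1$ and every $\e>0$. By \eqref{b4}, $u_b(t)$ is bounded in $H^s$ for each $s<-1/2$. By interpolation, it suffices to prove continuity in $H^{-1}$. We show that $\theta-c\mathbf 1_{x>0}$ belongs to $C([0,\infty),L^2)$.

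Fix a bounded time interval. On bounded sets of $x$, we have pointwise continuity in $t$ for $x\neq0$, and compactness in $L^2$ by the $H^s$ bound. The tail $x\to+\infty$ is uniformly small by \eqref{b3}. For $x\to-\infty$, \eqref{b5} gives
\[
\theta^2\lesssim k_0^{\e-1}/|x|\lesssim|x|^{-(3-\e)/2},
\]
which is integrable. This proves the continuity.

Next, \eqref{b1} and \eqref{b3} give $|u_b|\lesssim\kappa(\ell/|x|)^{1/4}=\Lambda(\kappa)^{1/2}(t|x|)^{-1/4}$ when $k_0\le C_0\kappa$. Together with \eqref{b2}, this yields $|u_b|\lesssim_\e t^{-1/4-\e}|x|^{-1/4}$ on bounded sets. So $u_b\in L^p_\loc$ for $p<4$. In particular $u_b^3\in L^1_\loc$, and $u_b$ solves the Cauchy problem in the sense of distributions. All polynomials in $\q B$ with $b(0)=\sinh c$ give the same datum $c\delta_0$.

(4) As $\e\to0$, the functions $\Lambda$ and $\kappa$ attached to $b_\e$ converge pointwise to those of $b_0$. Moreover $\Lambda(K)\lesssim\log(2+K)$, uniformly for $|\e|\le1$. The constants in Section \ref{sec:approx} are absolute. So the family $u_{b_\e}$ is precompact in $C^\infty_\loc$, and any limit point satisfies \eqref{b1}, \eqref{b3}, \eqref{b4}, \eqref{b5} and \eqref{b6} with $b=b_0$.

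As in Proposition \ref{prop:limit}, such a limit belongs to $\q I(+\infty)$ and satisfies \eqref{ident}. By Proposition \ref{prop:uniq} it is $u_{b_0}$. At $t=1$, the bounds \eqref{b2}, \eqref{b3} and those used in (3) are uniform in $\e$. They upgrade the convergence to $H^s\cap L^\infty$. The last assertion follows from (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:foc}]
The function $iu$ solves \eqref{mKdV}, so \eqref{lax}, \eqref{ricc} and \eqref{gauge} hold with $iu$ and $i\theta$ in place of $u$ and $\theta$. We take $k\ne0$ in the sector $\Im k\ge|k|/3$.

Let $\epsilon(t)$ be the larger of the oscillations of $\theta(t)$ on $\{x\ge1/4\}$ and on $\{x\le-1/4\}$. On each of these half-lines, with $\theta$ normalized to vanish at the endpoint, \eqref{gauge} reads $\Theta_x=-ik(\sigma_3+O(\epsilon(t)))\Theta$. Choose $T_0$ so that $\epsilon(t)$ is small for $t<T_0$. Exponential dichotomies persist under such perturbations \cite{Co}. Hence the solutions bounded at $\pm\infty$ form a line $\C\Psi^\pm$. They decay at least like $e^{-|k||x|/4}$, and $f_\pm=O(\epsilon(t))$ on the corresponding half-line. In the same way, $f_\pm(t,x,k)\to0$ as $t\to0^+$ whenever $\pm x>0$.

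For fixed $t$ and large $k$, \eqref{ricc} propagates the bound $|f_\pm|\le1$ to any given bounded interval. So the asymptotics in (W1) remain valid.

By the growth assumption, the propagator of \eqref{lax} from time $t'$ to time $t$ has norm at most $\exp(C|t-t'|(1+|x|))$. Here $C$ depends on $k$ and on a compact time interval. Thus the propagator preserves the decay of $\Psi^\pm$ over short time steps, and the conclusion of Lemma \ref{lem:transport} holds on $(0,T_0)$. Our sector and its opposite leave gaps smaller than $\pi/3$. So the proof of Proposition \ref{prop:uniq} applies: $u$ is determined on $(0,T_0)$ by $v_+=(0,1)^\top$ and the line $\C v_-$.

Choose $t_n\to0$ such that $\exp(i\int_{-1}^1u(t_n))$ converges, say to $e^{ic}$. The matrix $e^{2i\theta\sigma_1}$ is unitary. Hence \eqref{gauge} gives, for $\e|k|\le1$,
\[
\q T(\e,-\e)=e^{ic\sigma_1}+O(\e|k|)+o(1)\qquad\text{as }n\to\infty .
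\]
Letting $n\to\infty$ and then $\e\to0$, we find that $v_-$ is proportional to $e^{-ik\sigma_3}e^{ic\sigma_1}(1,0)^\top$.

For $\lambda\in[1/2,1]$, the same argument applies on $(0,T_0)$ to $\lambda u(\lambda^3t,\lambda x)$. Along the times $t_n/\lambda^3$ it gives the same $c$. So this solution equals $u$, which is therefore self-similar on $(0,T_0)$.
\end{proof}

\end{document}
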